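\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\Aa}{\mathcal A}
\newcommand{\tA}{\tilde{\mathcal A}}
\newcommand{\PP}{\mathcal P}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\nat}{\natural}
\newcommand{\hmu}{\hat\mu}
\newcommand{\HF}{\operatorname{HF}}
\newcommand{\CF}{\operatorname{CF}}
\newcommand{\QH}{\operatorname{QH}}
\newcommand{\Fix}{\operatorname{Fix}}

\begin{document}

\title[Squares in Floer homology and the Conley conjecture]
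{Squares in Floer homology and the Conley conjecture for
  non-isolated fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  We extend the Conley conjecture to Hamiltonian diffeomorphisms with
  non-isolated fixed points. On a closed symplectically aspherical
  manifold, we show that the mean actions of contractible periodic
  orbits take infinitely many values unless some connected component
  of the fixed point set is non-displaceable. A similar result holds
  for negative monotone manifolds which are weakly monotone. No
  regularity of the fixed point set is required. We derive this from a
  strict subadditivity theorem for spectral invariants, valid on every
  closed weakly monotone manifold. The main tool is that, over $\F_2$,
  the square of a Floer homology class in an action window lifts to a
  window twice as long.
\end{abstract}

\maketitle

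\tableofcontents

\section{Introduction}

\subsection{Introduction}
This paper concerns the behavior of filtered Floer homology classes
under iterations of a Hamiltonian whose fixed point set is allowed to
be complicated.

The Conley conjecture asserts that on many closed symplectic manifolds
every Hamiltonian diffeomorphism has infinitely many periodic
points. It was proved for tori by Hingston, \cite{Hi}, for
symplectically aspherical manifolds by Ginzburg, \cite{Gi}, and later
for Calabi--Yau, negative monotone and some other manifolds; see
\cite{GG:ai,GG:nm,GG:rev,He} and the survey \cite{GG:survey}. The
substance of these theorems lies in the case of finitely many fixed
points. In that case they produce new orbits of arbitrarily large
period. When the fixed point set is a Cantor set or contains a small
circle, their conclusion holds for a trivial reason. In dimension two
much more is known, by the results of Franks and Handel, \cite{FH},
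and Le Calvez, \cite{LC}.

Isolation enters the proofs through local Floer homology. If no new
orbits appear, the fundamental class is carried by a symplectically
degenerate maximum. Such a point is then shown to force new orbits,
either by an analysis of the flow near it, \cite{Gi,GG:gap,Hi}, or, in
the recent work of Bai, Shelukhin, Wilkins and Xu, \cite{BSWX}, by
means of the equivariant pair-of-pants product. Closest to this paper
are the approach of Ginzburg and G\"urel, \cite{GG:rev}, based on
subadditivity of spectral invariants, and that of \c Cineli,
\cite{Ci}, based on a nilpotence property of the product in the local
Floer homology of an isolated orbit. Conley-type results for some
non-isolated fixed point sets, subject to finiteness and index
conditions, were obtained by Atallah and Shelukhin, \cite{AS}. Another
group of results treats maps with displaceable support; see
\cite{Gu,Sc,Vi}.

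Here we replace isolation by the condition that each connected
component of the fixed point set is displaceable. This condition is
imposed on the map alone, not on its iterates, and it cannot be
dropped.

Our starting point is the comparison between the Floer homology of a
Hamiltonian and that of its iterates. The Smith inequality of
\c Cineli and Ginzburg, \cite{CG}, and its filtered versions,
\cite{Se,Sh,ShZh}, show that Floer homology over $\F_2$ cannot shrink
when the Hamiltonian is doubled. In \cite{Se} this is a consequence of
the injectivity of the equivariant square. We study the ordinary square
and prove a vanishing result for it, which rests on three
observations.

First, over $\F_2$ the square of a class lifts to an action window of
twice the length. Thus, by repeated squaring, information about a very
short window turns into information about windows of arbitrary
length. Secondly, in a long window a class concentrated on a
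displaceable set dies after a bounded shift of action. Finally, in a
short window the product of classes of the $k$th and the $l$th
iterates is concentrated near the points which are both $k$- and
$l$-periodic. For coprime $k$ and $l$ these are the fixed points.

The algebra behind the first observation goes back to Browder's work
on the Bockstein spectral sequence, \cite{Br}. The second is akin to
the vanishing theorems for displaceable sets in \cite{EP,MSV}, and our
proof of it uses an argument of Kislev and Shelukhin, \cite{KS}.

\subsection{Main results}

\subsubsection{The mean action spectrum}
Let $(M^{2n},\omega)$ be a closed connected weakly monotone symplectic
manifold, and let $\varphi=\varphi_H$ be generated by a one-periodic
Hamiltonian $H$. We write $H^{\nat k}$ for $H$ regarded as
$k$-periodic and $\Fix_c(\varphi^k)$ for the compact set of initial
points of contractible $k$-periodic orbits. A set $Z\subset M$ is
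\emph{displaceable} if $\psi(\bar Z)\cap \bar Z=\emptyset$ for some
Hamiltonian diffeomorphism $\psi$. Denote by $c(H)$ the spectral
invariant of the fundamental class over $\F_2$. By the triangle
inequality, we have a well-defined limit
\[
  \zeta(H):=\lim_{k\to\infty}\frac{c(H^{\nat k})}{k}
  =\inf_{k}\frac{c(H^{\nat k})}{k}.
\]

Assume for the moment that
\begin{equation}
  \label{eq:nonpos}
  [\omega]=\lambda\, c_1(TM)\ \text{ on }\pi_2(M)
  \quad\text{for some }\lambda\leq 0 .
\end{equation}
The case $\lambda=0$ is that of $\omega|_{\pi_2(M)}=0$, and then $M$
is automatically weakly monotone. The \emph{mean action} of a
contractible $k$-periodic orbit $x$ is
\[
  \tA(x):=\frac1k\Big(\Aa_{H^{\nat k}}(\bar x)
  -\frac{\lambda}{2}\,\hmu(\bar x)\Big),
\]
where $\Aa$ is the action and $\hmu$ is the mean index; cf.\
\cite{GG:ai}. It is independent of the capping $\bar x$ and does not
change when $x$ is iterated.

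\begin{Theorem}[Conley Conjecture without Isolation]
  \label{thm:1}
  Let $M$ satisfy \eqref{eq:nonpos}. Assume that every connected
  component of $\Fix_c(\varphi)$ is displaceable. Then there is a
  sequence of contractible periodic orbits whose mean actions strictly
  decrease to $\zeta(H)$. In particular, the mean action takes
  infinitely many values on simple periodic orbits.
\end{Theorem}

Here an orbit counts as simple if it is not an iterate of another
contractible orbit. The hypothesis holds, for instance, when
$\Fix_c(\varphi)$ is finite, or totally disconnected, or is contained
in a finite union of submanifolds of dimension less than $n$. (In the
last case the set is displaced by a generic small Hamiltonian
diffeomorphism.) Thus Theorem \ref{thm:1} contains the Conley
conjecture for these manifolds. The proof does not use symplectically
degenerate maxima.

\begin{Corollary}
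  \label{cor:prime}
  In the setting of Theorem \ref{thm:1}, assume in addition that $\tA$
  takes finitely many values on $\Fix_c(\varphi)$. Then every
  sufficiently large prime is the minimal period of a contractible
  periodic orbit. The additional assumption is automatically satisfied
  when $\omega|_{\pi_2(M)}=0$ and $\varphi$ is real analytic.
\end{Corollary}

On tori the hypothesis can be made purely topological. Let us call a
compact set $Z\subset M$ \emph{inessential} if it has a neighborhood
in which every loop is contractible in $M$.

\begin{Corollary}
  \label{cor:tori}
  Let $M$ be the torus $\T^{2n}$ with a linear symplectic form, a
  surface of positive genus, or a product of such manifolds. If
  $\Fix_c(\varphi)$ is inessential, then the mean action takes
  infinitely many values on contractible periodic orbits.
\end{Corollary}

\begin{Example}
  The hypothesis on the fixed point set is necessary. Let
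  $H=\cos 2\pi x_1$ on $\T^{2n}$. The contractible periodic orbits are
  precisely the critical points of $H$. They form two non-displaceable
  hypersurfaces, and the mean action takes only the values $\pm1$. When
  $n\geq 2$ and the Hamiltonian vector field of $x_1$ has an irrational
  direction, as in Zehnder's example, \cite{Ze}, there are no other
  periodic points at all. The irrational rotation of $S^2$ shows that
  Theorem \ref{thm:1} fails for $\lambda>0$.
\end{Example}

\subsubsection{Strict subadditivity}
Theorem \ref{thm:1} is a consequence of the following result, in which
\eqref{eq:nonpos} is not assumed.

\begin{Theorem}[Strict Subadditivity]
  \label{thm:2}
  Let $M$ be closed and weakly monotone. Assume that
  \[
    c(H^{\nat k})=k\zeta(H)\quad\text{and}\quad
    c(H^{\nat l})=l\zeta(H)
  \]
  for some coprime $k,l\in\N$. Then $\Fix_c(\varphi)$ has a
  non-displaceable connected component.
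\end{Theorem}

The case $k=l=1$ is allowed. Coprimality is essential. Indeed, for a
non-trivial rational rotation of $S^2$ the equality
$c(H^{\nat k})=k\zeta(H)$ holds whenever $H^{\nat k}$ generates a
contractible loop, while $\varphi$ has only two fixed points.

\begin{Remark}
  \label{rmk:limits}
  Let us point out what is not proved here. For a smooth map the action
  can take infinitely many values on the fixed points. Hence Theorem
  \ref{thm:1} by itself does not show that the minimal periods are
  unbounded, and this is the reason for the extra assumption in
  Corollary \ref{cor:prime}. Furthermore, although Theorem \ref{thm:2}
  holds for positive monotone manifolds, it does not settle the
  Hofer--Zehnder conjecture for them; cf.\ \cite{Sh}.
\end{Remark}

In Section \ref{sec:prelim} we collect the properties of Floer
homology that we need. The main technical result, Theorem
\ref{thm:nilp}, is proved in Section \ref{sec:squares}, and the
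results stated above are derived from it in Section \ref{sec:proofs}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Conventions and basic definitions}
A Hamiltonian is a smooth function
$F\colon(\R/\tau\Z)\times M\to\R$ of some period $\tau>0$. It is not
assumed to be normalized. We denote by $\PP(F)$ the compact set of its
contractible $\tau$-periodic orbits. Our sign conventions are those of
\cite{CG}: $i_{X_F}\omega=-dF$, and for a loop $x$ with capping $D$,
\[
  \Aa_F(x,D)=-\int_D\omega+\int_0^\tau F(t,x(t))\,dt .
\]
A non-degenerate maximum of a small autonomous Hamiltonian has
Conley--Zehnder index $n$. Recapping by a sphere $B$ lowers the action
by $\omega(B)$ and the mean index by $2c_1(B)$.

After a time reparametrization, which affects neither the time-one map
nor the actions, we may assume that $H$ vanishes for $t$ near $0$. For
two Hamiltonians with this property we denote by $F*G$ their
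concatenation: first $F$ and then $G$. The periods add up, and
$F^{\nat k}=F*\cdots*F$. In a concatenation, a function $K$ on $M$
stands for the Hamiltonian $\rho(t)K$ of period one, where $\rho\geq0$
is a bump function supported in $(0,1)$ with $\int\rho=1$.

\subsection{Floer homology and products}
We refer to \cite{HS,MS,Sa,Sc} for the constructions recalled in this
section.

\subsubsection{Filtered Floer homology}
Let $\Lambda$ be the field of formal series $\sum a_iT^{\lambda_i}$,
where $a_i\in\F_2$ and $\lambda_i\to\infty$. Let
$\Lambda_0\subset\Lambda$ be the subring given by the condition
$\lambda_i\geq0$. For a non-degenerate Hamiltonian $F$, the Floer
complex $\CF(F)$ over $\Lambda$ is filtered by the action, and
multiplication by $T^a$ lowers the action by $a$. We thus have the
groups $\HF^{<b}(F)$ and $\HF^{[a,\,b)}(F)$.

For an arbitrary $F$, we define these groups as the direct limits,
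with respect to the monotone continuation maps, over all
non-degenerate $F'>F$. Exact sequences pass to the limit. The total
homology is the quantum homology $\QH(M)$, and the natural map
$\HF^{<0}(0)\to\QH(M)$ is one-to-one. We say that a class in
$\HF^{<0}(F)$ \emph{represents} its image in $\QH(M)$. Thus
\[
  c(F)=\inf\big\{b\mid T^b[M]\text{ is represented by a class in }
  \HF^{<0}(F)\big\}.
\]
For a function $K$ on $M$, we have $c(K)\leq \max K$ and
$c(K+a)=c(K)+a$. If $K$ is supported in an open set $U$ with
displacement energy $e(U)$, then
\begin{equation}
  \label{eq:energy}
  c(K)\leq e(U).
\end{equation}
This is the energy--capacity inequality; see, e.g., \cite{Us}.

For $L>0$, consider the $\Lambda_0$-module
\[
  V_L(F):=\HF^{[-L,\,0)}(F).
\]
It is annihilated by $T^L$. We refer to the quotient maps
$\HF^{<0}(F)\to V_L(F)\to V_{L'}(F)$, where $L'\leq L$, as
\emph{reductions}. Identifying $\HF^{[-2L,\,-L)}(F)$ with $V_L(F)$ by
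means of $T^L$, we obtain the exact sequence
\begin{equation}
  \label{eq:bock}
  V_{2L}(F)\longrightarrow V_L(F)
  \stackrel{\beta}{\longrightarrow}V_L(F).
\end{equation}
Explicitly, $\beta[\xi]=[T^{-L}\partial\xi]$ for a chain $\xi$ of
negative action with $\partial\xi$ of action below $-L$.

\subsubsection{Operations}
\label{sec:operations}
A Hamiltonian connection on a punctured sphere whose curvature has the
sign of a decreasing homotopy induces an action non-increasing map of
Floer complexes. Connections homotopic within this class give chain
homotopic maps, and the chain homotopy is also action
non-increasing. Gluing of surfaces corresponds to composition of
maps. The strict inequality $F'>F$ in the definition of the direct
limit leaves room for the perturbations needed for transversality.

We will use the following standard instances of this principle. They
hold for both $\HF^{<0}$ and $V_L$. All maps below are
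$\Lambda_0$-linear, and those in (F1), (F2) and (F4) induce the
identity on $\QH(M)$.

\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item \emph{Monotone maps.} For $F_0\geq F_1$ there is a map
  $V_L(F_0)\to V_L(F_1)$, and these maps are functorial.

\item \emph{Change of time.} The time shift gives an isomorphism
  $V_L(F*G)\cong V_L(G*F)$. Inserting the zero Hamiltonian gives an
  isomorphism $V_L(F)\cong V_L(F*0)$. Both commute with the monotone
  maps.

\item \emph{Product.} The pair-of-pants product
  $V_L(F)\otimes V_L(G)\to V_L(F*G)$ is induced by a chain map which
  is subadditive with respect to the action. It is associative,
  commutes with the monotone maps and corresponds to the quantum
  product on $\QH(M)$. For $\delta>0$, the product with
  $T^\delta[M]\in\HF^{<0}(0)$ is multiplication by $T^\delta$.

\item \emph{Loops.} Let $K$ be a function on $M$ and let
  $\ell_t=\varphi_K^{\nu(t)}$, where $\nu$ is a periodic function
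  vanishing near $t=0$. Composition with $\ell_t$ identifies the
  filtered homology of $F$ with that of
  $\nu'(t)K+F\circ\ell_t^{-1}$, and this identification commutes with
  the monotone maps and the products. In particular, when a segment of
  a Hamiltonian has the form $\rho(t)K$, for any compactly supported
  function $\rho$, the homology depends only on $\int\rho$. For
  example,
  \[
    V_L\big(F*K*(-K)\big)=V_L(F).
  \]
  If $K\geq0$, the monotone map for $\rho_0\geq\rho_1$ depends only on
  $\int\rho_0$ and $\int\rho_1$.
\end{enumerate}

The last assertion holds because over the segment the connection has
the form $K\otimes\alpha$, where $\alpha$ is a one-form with
$d\alpha\leq0$, and such forms with fixed ends constitute a convex
set.

For a function $K\geq0$, we denote by
\[
  \kappa_K\colon V_L(F*K)\to V_L(F)
\]
the monotone map. Let $\theta_K^\delta\in\HF^{<0}(-K)$, where
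$\delta>0$, be the image of $T^\delta[M]\in\HF^{<0}(0)$ under the
monotone map. By (F4), $\kappa_K$ is equal to the monotone map from
$F*K*0$ to $F*K*(-K)$. Therefore, by (F3),
\begin{equation}
  \label{eq:theta}
  T^\delta\kappa_K(y)=y\cdot\theta_K^\delta .
\end{equation}

\subsubsection{Short action windows}
The next lemma is a version of the standard argument underlying the
definition of local Floer homology; cf.\ \cite{GG:gap,Sa}. We include
a proof since the orbits are not assumed to be isolated.

\begin{Lemma}
  \label{lemma:local}
  Let $\PP(F)=\ZZ_0\sqcup\dots\sqcup\ZZ_r$ be a partition into closed
  subsets. Then for all sufficiently small $L$ there is a decomposition
  \[
    V_L(F)=V_L(F,\ZZ_0)\oplus\dots\oplus V_L(F,\ZZ_r)
  \]
  with the following property. Let $G\geq F$. Assume that on a
  neighborhood of the graphs of the orbits from $\ZZ_i$ the difference
  $G-F$ depends only on $t$, and let $a\geq 0$ be its integral. Then for
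  all sufficiently small $L$, depending on $G$, the monotone map
  $\kappa\colon V_L(G)\to V_L(F)$ satisfies the conditions:
  \begin{enumerate}[label=\textup{(\roman*)}]
  \item the $\ZZ_i$-component of every class in the image of $\kappa$
    is divisible by $T^a$;
  \item if $a=0$, the image of $\kappa$ contains $V_L(F,\ZZ_i)$.
  \end{enumerate}
\end{Lemma}

\begin{proof}
  Equip the space of contractible loops with the $C^0$-distance. Fix
  $R>0$ so small that the $2R$-neighborhoods of the sets $\ZZ_j$ are
  disjoint and that $G-F$ depends only on $t$ near the graph of every
  loop in the $2R$-neighborhood of $\ZZ_i$. By the Arzel\`a--Ascoli
  theorem, there is $\epsilon>0$ such that
  \begin{equation}
    \label{eq:approx}
    \|\dot z-X_F(z)\|_{C^0}\geq\epsilon
  \end{equation}
  for every loop $z$ at distance exactly $R$ from one of the sets
  $\ZZ_j$.

  Consider solutions $u$ of the Floer equation for $F$ or $G$, or of
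  the continuation equation for the linear homotopy from $G$ to $F$,
  or for $C^\infty$-small perturbations of these data. Then
  $\|\partial_su\|_{C^0}$ is as small as we please once the energy of
  $u$ is small enough. Indeed, otherwise, since small energy excludes
  bubbling, translates of a sequence of solutions would converge to a
  solution with zero energy and $\partial_su\neq0$.

  By \eqref{eq:approx}, a low energy solution for $F$ therefore never
  crosses the boundary of the $R$-neighborhood of any $\ZZ_j$. The
  same is true for $G$, for the homotopy and the $R$-neighborhood of
  $\ZZ_i$, because all the Hamiltonian vector fields involved agree
  there.

  Only solutions of energy less than $L$ contribute to $V_L$ and to
  the monotone maps. Hence, for small $L$, the complex computing $V_L$
  for a small non-degenerate perturbation $F'>F$ splits according to
  the sets $\ZZ_j$. This splitting is respected by the maps in the
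  direct limit, which gives the required decomposition.

  Choose a non-degenerate perturbation $G'\geq F'$ of $G$ with
  $G'-F'=G-F$ near the graphs of the orbits from $\ZZ_i$. The orbits
  of $G'$ close to $\ZZ_i$ also generate a direct summand, and
  $\kappa$ maps this summand and its complement to their counterparts
  for $F'$. Near $\ZZ_i$ the homotopy changes the Hamiltonian only by
  a function of time. Thus on this summand $\kappa$ is $T^a$ times an
  isomorphism, and both assertions follow.
\end{proof}

\section{Squares in filtered Floer homology}
\label{sec:squares}

\subsection{Lifting of squares}
For two different Hamiltonians the product is commutative only up to
the time shift. For equal Hamiltonians the shift can be removed.

\begin{Lemma}
  \label{lemma:comm}
  The product $V_L(F)\otimes V_L(F)\to V_L(F^{\nat2})$ is commutative.
\end{Lemma}

\begin{proof}
  Identify the Floer cylinder of $F$ with $\C\setminus\{0\}$ so that
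  the input end is at $0$ and the line $t=0$ is the positive real
  axis. For $|w|=1$, consider the double cover
  \[
    S_w=\C\setminus\{\pm\sqrt{-w}\,\}\longrightarrow\C\setminus\{0\},
    \qquad z\mapsto z^2+w,
  \]
  branched over $w$. Equip $S_w$ with the pull-back of the flat
  connection $F\,dt$. The surface $S_w$ is a pair of pants with two
  inputs carrying the Hamiltonian $F$ and one output, at $z=\infty$,
  carrying $F^{\nat2}$. We parametrize the output using the coordinate
  $z$, which does not depend on $w$. For $w=1$, these data define the
  product.

  When $w$ goes once around the unit circle, we return to the same
  surface with the same connection and the same parametrization of the
  output. However, the two inputs $\pm\sqrt{-w}$ are exchanged. All
  connections in this family are flat. Hence the family gives an
  action non-increasing chain homotopy between the products $xy$ and
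  $yx$.
\end{proof}

\begin{Lemma}
  \label{lemma:square}
  The squaring map $V_L(F)\to V_L(F^{\nat2})$ has the following
  properties:
  \begin{enumerate}[label=\textup{(\roman*)}]
  \item it is additive;
  \item every square is the reduction of a class in
    $V_{2L}(F^{\nat2})$;
  \item if the reduction of $x\in V_L(F)$ to $V_{L/2}(F)$ is zero,
    then $x^2=0$.
  \end{enumerate}
\end{Lemma}

\begin{proof}
  Since the ground field has characteristic two, (i) follows from
  Lemma \ref{lemma:comm}. The product is induced by a chain map, and
  hence the map $\beta$ from \eqref{eq:bock} satisfies the Leibniz
  rule. By Lemma \ref{lemma:comm} again,
  \[
    \beta(x^2)=\beta(x)\,x+x\,\beta(x)=0,
  \]
  and (ii) follows from the exactness of \eqref{eq:bock}. In (iii),
  the class $x$ is given by a chain of action below $-L/2$. The square
  of this chain has action below $-L$.
\end{proof}

\subsection{Displaceable sets}
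Let $U\subset M$ be a displaceable open set. A \emph{well} over $U$ is
a function
\[
  K=A(1-\chi),
\]
where $\chi\colon M\to[0,\,1]$ is supported in $U$ and $A\geq e(U)+4$.
We call a class in $V_L(F)$ \emph{negligible} if it lies in the image
of $\kappa_K$ for some well $K$.

\begin{Lemma}
  \label{lemma:well}
  Let $K$ be a well over $U$ and let $E=e(U)+3$. Then for every
  Hamiltonian $F$, every $m\in\N$ and every $L'\leq m$, the image of
  the monotone map
  \[
    V_{L'}\big((F*K)^{\nat m}\big)\to V_{L'}\big((F*0)^{\nat m}\big)
  \]
  is annihilated by $T^E$.
\end{Lemma}

The point of the lemma is that $E$ is independent of $m$.

\begin{proof}
  Set $e=e(U)$ and $\theta=\theta^1_K$. We have $c(K)\leq A$ and, by
  \eqref{eq:energy},
  \[
    c(-K)=c(A\chi)-A\leq e-A .
  \]
  Hence there exist classes $\xi\in\HF^{<0}(K)$ and
  $\xi'\in\HF^{<0}(-K)$ representing $T^{A+1}[M]$ and
  $T^{e+1-A}[M]$, respectively. By (F4), the products $\theta\xi$ and
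  $\xi\xi'$ lie in $\HF^{<0}(0)$, which injects into $\QH(M)$. Therefore,
  \[
    \theta\xi=T^{A+2}[M]\quad\text{and}\quad\xi\xi'=T^{e+2}[M].
  \]
  By associativity, $T^{e+2}\theta=\theta\xi\xi'=T^{A+2}\xi'$ in
  $\HF^{<0}(-K)$; cf.\ \cite{KS}. Combining this with
  \eqref{eq:theta}, we see that for any Hamiltonian $G$ and any
  $y\in V_{L'}(G*K)$,
  \[
    T^{E}\kappa_K(y)=T^{A+2}\,y\cdot\xi'.
  \]
  Since $A\geq E+1$, we can write this as
  \begin{equation}
    \label{eq:gain}
    T^E\kappa_K=T^{E+1}\kappa'
  \end{equation}
  for some $\Lambda_0$-linear map
  $\kappa'\colon V_{L'}(G*K)\to V_{L'}(G)$.

  The map in the statement of the lemma is a composition
  $\kappa_1\cdots\kappa_m$, where each factor replaces one copy of $K$
  by zero. Up to a time shift, each factor has the form $\kappa_K$, and
  so \eqref{eq:gain} applies to it. Moving $T^E$ through the
  composition one factor at a time, we obtain
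  \[
    T^E\kappa_1\cdots\kappa_m=T^{E+m}\kappa_1'\cdots\kappa_m'.
  \]
  The right hand side is zero, because $T^m$ annihilates $V_{L'}$.
\end{proof}

\subsection{The nilpotence theorem}
We can now show that a class which is a sum of negligible ones in a
short window loses action at a linear rate when raised to high powers.

\begin{Theorem}[Nilpotence]
  \label{thm:nilp}
  Let $\sigma\in\HF^{<0}(F)$ represent $T^b[M]$ and let $0<L\leq1$.
  Assume that the reduction of $\sigma$ to $V_L(F)$ is a finite sum of
  negligible classes. Then
  \[
    \zeta(F)\leq b-L/2 .
  \]
\end{Theorem}

\begin{proof}
  Write the reduction of $\sigma$ as $\sum_i\kappa_{K_i}(y_i)$, where
  $K_i$ is a well over $U_i$. Set
  \[
    L_j=2^jL,\qquad F_j=(F*0)^{\nat 2^j},\qquad
    F_{i,j}=(F*K_i)^{\nat 2^j}.
  \]
  Starting with $y_{i,0}=y_i$, use Lemma \ref{lemma:square}(ii) to
  inductively choose classes
  \[
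    y_{i,j}\in V_{L_j}(F_{i,j})
  \]
  so that the reduction of $y_{i,j+1}$ to $V_{L_j}(F_{i,j+1})$ is
  $y_{i,j}^2$. Let $x_{i,j}\in V_{L_j}(F_j)$ be the image of $y_{i,j}$
  under the monotone map. Since the monotone maps commute with
  products, the reduction of $x_{i,j+1}$ is $x_{i,j}^2$.

  Likewise, set $\sigma_0=\sigma$ and
  $\sigma_{j+1}=\sigma_j^2\in\HF^{<0}(F_{j+1})$. The class $\sigma_j$
  represents $T^{2^jb}[M]$. Keeping the same notation for its
  reductions, consider
  \[
    z_j=\sigma_j+\sum_i x_{i,j}\in V_{L_j}(F_j).
  \]

  We claim that the reduction of $z_j$ to $V_{L_j/2}(F_j)$ vanishes
  for all $j$. This is clear for $j=0$, since $z_0=0$. Assume that the
  claim holds for $j$. By Lemma \ref{lemma:square}(i), the reduction
  of $z_{j+1}$ to $V_{L_j}(F_{j+1})$ is
  \[
    \sigma_j^2+\sum_i x_{i,j}^2=z_j^2 ,
  \]
  and $z_j^2=0$ by Lemma \ref{lemma:square}(iii). As $L_j=L_{j+1}/2$,
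  this proves the claim.

  Let $E=\max_i e(U_i)+3$. By Lemma \ref{lemma:well} with $m=2^j$, we
  have $T^Ex_{i,j}=0$ for all $i$ and $j$. Together with the claim,
  this shows that the reduction of $T^E\sigma_j$ to $V_{L_j/2}(F_j)$
  is zero. Thus $T^E\sigma_j$ comes from $\HF^{<-L_j/2}(F_j)$. Since
  this class represents $T^{E+2^jb}[M]$,
  \[
    c\big(F^{\nat 2^j}\big)=c(F_j)\leq E+2^j(b-L/2).
  \]
  It remains to divide by $2^j$ and let $j\to\infty$.
\end{proof}

\begin{Remark}
  The lifts $y_{i,j}$ are not canonical, and their sum approximates
  $\sigma_j$ only in the upper half of the window. This accounts for
  the factor $1/2$ in the theorem. The choice of characteristic two is
  essential for the argument. Over $\F_p$ the Leibniz rule still only
  doubles the window, while the $p$th power multiplies the period by
  $p$.
\end{Remark}

\section{Periodic orbits -- Proofs of Theorems \ref{thm:1} and
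  \ref{thm:2}}
\label{sec:proofs}

\subsection{Products of two iterates}
The sets $\Fix_c(\varphi^k)$ are not assumed to be displaceable when
$k>1$, and so Theorem \ref{thm:nilp} cannot be applied to
$H^{\nat k}$ directly. The next two lemmas overcome this difficulty.
Informally, the first one says that the support of a product is
contained in the intersection of the supports of the factors. The
second one says that in a short window an arbitrarily small function
is as good as a well.

\begin{Lemma}
  \label{lemma:inter}
  Let $f\geq0$ and $g\geq0$ be functions on $M$, and let
  $\chi\colon M\to[0,\,1]$ be equal to one near their common zero
  set. Set $h=\eta(1-\chi)$. If $\eta>0$ is sufficiently small, then
  for all $F$ and $L$ the image of the monotone map
  \[
    V_L(F*f*g)\to V_L(F)
  \]
  is contained in the image of $\kappa_h$.
\end{Lemma}

\begin{proof}
  The segment $f*(sg)$, where $s\in[0,\,1]$, has the form
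  $\rho_1(t)f+s\rho_2(t)g$. Here $\rho_1$ and $\rho_2$ are bump
  functions on two consecutive unit intervals. Let us apply (F4) to
  the loop $\ell_t=\varphi_f^{\nu(t)}$ with $\nu'=\rho_2-\rho_1$.
  Since $f\circ\ell_t^{-1}=f$, the segment turns into
  \[
    \rho_2(t)\big(f+s\,g\circ\ell_t^{-1}\big).
  \]
  The map in the statement can be obtained by first decreasing $s$ to
  zero and then decreasing $f$ to zero. By (F4), it is identified with
  the monotone map which decreases the segment
  $\rho_2(t)(f+g\circ\ell_t^{-1})$ to zero.

  Every zero of $f$ is a critical point of $f$ and is therefore fixed
  by $\ell_t$. Hence the function $f+g\circ\ell_t^{-1}$ vanishes
  exactly on the common zero set of $f$ and $g$. By compactness,
  $f+g\circ\ell_t^{-1}\geq h$ for all $t$ when $\eta$ is small. Then,
  by (F1), the monotone map factors through $\kappa_h$.
\end{proof}

\begin{Lemma}
  \label{lemma:shallow}
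  Let $U_1,\dots,U_r$ be disjoint displaceable open sets. Let
  $\chi\colon M\to[0,\,1]$ be supported in their union and have no
  critical values in $(0,\,1)$. Set $h=\eta(1-\chi)$, where $\eta>0$ is
  so small that all one-periodic orbits of $h$ are constant. Then there
  is $L_0>0$ with the following property. For all $F$, all $L\leq L_0$
  and all $\delta>0$, every class in the image of
  $T^\delta\kappa_h\colon V_L(F*h)\to V_L(F)$ is a sum of negligible
  classes.
\end{Lemma}

\begin{proof}
  The set $\PP(-h)$ is the disjoint union of the closed sets
  \[
    \ZZ_0=\{\chi=0\}\quad\text{and}\quad
    \ZZ_i=\{\chi=1\}\cap U_i,\quad i=1,\dots,r.
  \]
  For small $L$, let $\theta_0+\dots+\theta_r$ be the decomposition of
  the reduction of $\theta^\delta_h$ to $V_L(-h)$ given by Lemma
  \ref{lemma:local}.

  We first show that $\theta_0=0$. Pick a function $h'$ such that
  $0\leq h'\leq h$ and $h'=h-\eta/2$ near $\ZZ_0$. The class
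  $\theta_h^\delta$ is the image of $\theta_{h'}^\delta$ under the
  monotone map. By Lemma \ref{lemma:local}(i), $\theta_0$ is divisible
  by $T^{\eta/2}$ when $L$ is small. Hence $\theta_0=0$ once we also
  have $L\leq\eta/2$.

  For $i\geq1$, pick a well $K_i$ over $U_i$ vanishing near $\ZZ_i$.
  By Lemma \ref{lemma:local}(ii), when $L$ is small,
  $\theta_i=\kappa_{K_i}(w_i)$ for some
  $w_i\in V_L\big((-h)*K_i\big)$. Note that the bounds on $L$ imposed
  so far depend only on $h$, $h'$ and $K_i$, but not on $\delta$ or
  $F$.

  Now let $y\in V_L(F*h)$. By \eqref{eq:theta} and (F3),
  \[
    T^\delta\kappa_h(y)=y\cdot\theta_h^\delta
    =\sum_{i=1}^r y\cdot\kappa_{K_i}(w_i)
    =\sum_{i=1}^r\kappa_{K_i}(y\cdot w_i),
  \]
  where $y\cdot w_i\in V_L\big(F*h*(-h)*K_i\big)=V_L(F*K_i)$. Every
  term on the right is negligible.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:2}]
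  Set $\zeta=\zeta(H)$ and $Z_j=\Fix_c(\varphi^j)$. Arguing by
  contradiction, assume that every connected component of $Z_1$ is
  displaceable.

  \emph{Step 1: The auxiliary data.} A displaceable compact set has a
  displaceable neighborhood. In a compact Hausdorff space, every
  connected component is the intersection of the open and closed sets
  containing it. Hence $Z_1$ can be split into finitely many disjoint
  closed displaceable subsets. We fix disjoint displaceable open sets
  $U_1,\dots,U_r$ whose union $U$ contains $Z_1$.

  Next, observe that $Z_k\cap Z_l=Z_1$. Indeed, since $k$ and $l$ are
  coprime, a point $z$ of the intersection is fixed by $\varphi$. The
  $k$th and the $l$th powers of the class of its orbit in $\pi_1(M,z)$
  are trivial, and hence so is the class itself. Therefore, $Z_k$ and
  $Z_l$ have closed neighborhoods $N_k$ and $N_l$ with
  $N_k\cap N_l\subset U$. Let $f\geq0$ and $g\geq0$ be smooth functions
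  whose zero sets are $N_k$ and $N_l$, respectively.

  Pick a function $\chi\colon M\to[0,\,1]$ which is supported in $U$,
  is equal to one near $N_k\cap N_l$ and has no critical values in
  $(0,\,1)$. To meet the last condition, it suffices to compose any
  cut-off function with a monotone function which increases from $0$
  to $1$ over an interval of its regular values. Fix $\eta>0$ so small
  that Lemmas \ref{lemma:inter} and \ref{lemma:shallow} apply to
  $h=\eta(1-\chi)$.

  During the added time interval, the contractible periodic orbits of
  $H^{\nat k}*0$ rest at points of $Z_k$, near which $f=0$. Similarly,
  the orbits of $0*H^{\nat l}$ rest at points of $Z_l$, near which
  $g=0$. By Lemma \ref{lemma:local}(ii) for the trivial partition, the
  monotone maps
  \begin{equation}
    \label{eq:onto}
    V_L(H^{\nat k}*f)\to V_L(H^{\nat k})\quad\text{and}\quad
    V_L(g*H^{\nat l})\to V_L(H^{\nat l})
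  \end{equation}
  are onto when $L$ is small. We fix such an $L\leq\min\{1,L_0\}$,
  where $L_0$ is as in Lemma \ref{lemma:shallow}. Only then do we
  choose $\delta$ with $0<\delta<L/6$.

  \emph{Step 2: The contradiction.} By the hypothesis of the theorem,
  there exist classes
  \[
    \sigma'\in\HF^{<0}(H^{\nat k})\quad\text{and}\quad
    \sigma''\in\HF^{<0}(H^{\nat l})
  \]
  representing $T^{k\zeta+\delta}[M]$ and $T^{l\zeta+\delta}[M]$.
  Their reductions lie in the images of the maps
  \eqref{eq:onto}. Hence the reduction of $\sigma'\sigma''$ comes from
  $V_L(H^{\nat k}*f*g*H^{\nat l})$.

  Set $m=k+l$ and $F=H^{\nat m}$. Let $\sigma\in\HF^{<0}(F)$ be the
  image of $\sigma'\sigma''$ under the time shift which moves the
  segment $f*g$ to the end of the period. Then $\sigma$ represents
  $T^{m\zeta+2\delta}[M]$, and its reduction to $V_L(F)$ comes from
  $V_L(F*f*g)$. By Lemma \ref{lemma:inter}, this reduction lies in the
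  image of $\kappa_h$. By Lemma \ref{lemma:shallow}, the reduction of
  $T^\delta\sigma$ is a sum of negligible classes. Applying Theorem
  \ref{thm:nilp} to $T^\delta\sigma$, we conclude that
  \[
    m\zeta=\zeta(F)\leq m\zeta+3\delta-L/2<m\zeta,
  \]
  which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
  Set $c_k=c(H^{\nat k})$ and $\zeta=\zeta(H)$. The sequence $c_k$ is
  subadditive and $c_k\geq k\zeta$. Hence the set of $k$ with
  $c_k=k\zeta$ is closed under addition. If its greatest common divisor
  were one, it would contain two consecutive integers, contrary to
  Theorem \ref{thm:2}. Thus there exists an integer $d\geq2$ such that
  \begin{equation}
    \label{eq:strict}
    c_k>k\zeta\quad\text{whenever }d\nmid k .
  \end{equation}

  By \eqref{eq:nonpos}, the group $\omega(\pi_2(M))$ is discrete.
  Therefore, $c_k$ has a carrier, i.e., there is a capped $k$-periodic
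  orbit $\bar x_k$ with
  \[
    \Aa_{H^{\nat k}}(\bar x_k)=c_k;
  \]
  moreover, when $\lambda<0$, it can be chosen so that
  $0\leq\hmu(\bar x_k)\leq2n$. Such an orbit is obtained as a limit of
  carriers, of Conley--Zehnder index $n$, for non-degenerate
  perturbations of $H^{\nat k}$; see \cite{GG:ai,GG:nm,Sc}. Since
  $\lambda\leq0$,
  \begin{equation}
    \label{eq:carrier}
    \frac{c_k}{k}\leq\tA(x_k)\leq\frac{c_k+n|\lambda|}{k}.
  \end{equation}
  It follows that $\tA(x_k)\to\zeta$ and, by \eqref{eq:strict}, that
  $\tA(x_k)>\zeta$ when $d\nmid k$. A subsequence of the orbits $x_k$
  has the required property.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:prime}]
  Choose $\epsilon>0$ so that no contractible one-periodic orbit has
  mean action in $(\zeta,\,\zeta+\epsilon)$. By \eqref{eq:strict} and
  \eqref{eq:carrier}, $\tA(x_p)$ lies in this interval for all large
  primes $p$. By compactness, the one-periodic orbits of $H$ fall into
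  finitely many free homotopy classes. Hence, for large $p$, a
  one-periodic orbit whose $p$th iterate is contractible is itself
  contractible. Since $\tA$ is invariant under iterations, $x_p$ is
  not the iterate of a one-periodic orbit, and so its minimal period
  is $p$.

  If $\varphi$ is real analytic, its fixed point set is a compact
  analytic set, and hence a finite union of connected smooth
  strata. When $\omega|_{\pi_2(M)}=0$, the action is constant along
  every smooth path of contractible one-periodic orbits, because these
  orbits are its critical points. Thus it takes finitely many values
  on $\Fix_c(\varphi)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tori}]
  The universal cover $\tilde M$ is symplectomorphic to the standard
  $\R^{2n}$, and $\pi_1(M)$ is residually finite. Let $N$ be a compact
  neighborhood of $\Fix_c(\varphi)$ with smooth boundary in which every
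  loop is contractible in $M$. Then $N$ lifts homeomorphically to a
  compact set $\tilde N\subset\tilde M$. This set is displaced by the
  flow of a Hamiltonian supported in some compact set
  $B\supset\tilde N$.

  By residual finiteness, there is a finite regular cover $M'\to M$
  such that $B$ embeds into $M'$. The preimage of $N$ in $M'$ is the
  disjoint union of the translates of $\tilde N$ by the deck
  transformations, and each of these translates is displaceable. Thus
  the lift of $H$ to $M'$ satisfies the hypotheses of Theorem
  \ref{thm:1}. Its contractible periodic orbits project to
  contractible periodic orbits of $H$ with the same mean actions.
\end{proof}

\end{document}
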